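\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Inn}{Inn}
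\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cen}{C}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Rigid models and deformation spaces]{Rigid models and deformation
spaces \\ of lattices in solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polycyclic group has a subgroup of finite index which
is a rigid lattice in a simply connected, solvable Lie group. This yields
a second Bieberbach theorem for all virtually polycyclic groups without
non-trivial finite normal subgroups. We also extend the Mal'tsev
completion to an exact functor on virtually polycyclic groups. We then
determine the deformation space of an arbitrary lattice in an arbitrary
simply connected, solvable Lie group. It is always a Hausdorff complex
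manifold, made up of homogeneous pieces. We compute their dimensions and
give a necessary and sufficient condition for their number to be finite.
Every flag manifold, Hermitian symmetric space and period domain occurs
as a component.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in a simply connected, solvable Lie group $G$.
Denote by $\cX(\Gamma,G)$ the set of injective homomorphisms
$\Gamma\to G$ whose image is again a lattice, with the topology of
pointwise convergence. The \emph{deformation space} of $\Gamma$ in $G$ is
the quotient
$$
\cD(\Gamma,G)=\Aut(G)\backslash\cX(\Gamma,G),
$$
and $\Gamma$ is \emph{rigid} in $G$ if this space is a single point.

Lattices are rigid when $G$ is nilpotent, by Mal'tsev~\cite{Ma51}, and
when all eigenvalues in the adjoint representation of $G$ are real, by
Sait\^o~\cite{Sa57}. Many polycyclic groups have no finite index subgroup
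that is a lattice in a group of this kind, and for other $G$ rigidity
often fails. Starkov~\cite{St94} gave a criterion for rigidity and many
examples. Witte~\cite{Wi95} proved that representations of Zariski-dense
lattices extend virtually.

Baues and Klopsch~\cite{BK} began the study of $\cD(\Gamma,G)$ as a
space. Their main theorem says that it is finite under two hypotheses:
$\Gamma$ is Zariski-dense, and $G$ is \emph{unipotently connected}, which
means that its maximal nilpotent normal subgroup is connected. They
deduced that every polycyclic group virtually embeds as a lattice with
finite deformation space. Their examples show that this finite space can
be arbitrarily large, and that neither hypothesis can be dropped.

This leaves two basic questions. Can the ambient group always be chosen
so that Mal'tsev's theorem holds exactly? And what is the deformation
space when the two hypotheses fail? We answer both.

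\subsection*{Rigid models}

\begin{thmABC}\label{thm:A}
Let $\Gamma$ be a virtually polycyclic group. There are a simply
connected, unipotently connected, solvable Lie group $G$ and a finite
index subgroup $\Delta\le\Gamma$ which is a Zariski-dense lattice in $G$,
such that every finite index subgroup of $\Delta$ is rigid in $G$.
\end{thmABC}

The passage to $\Delta$ is unavoidable: Example~\ref{exm:flat} gives a
lattice that is rigid in no ambient group. It can be dispensed with if
finite holonomy is allowed. Put $\Aff(G)=G\rtimes\Aut(G)$. Call an
injective homomorphism $\rho\colon\Gamma\to\Aff(G)$
\emph{crystallographic} if $\rho(\Gamma)\cap G$ is a lattice in $G$ and
has finite index in $\rho(\Gamma)$.

\begin{corABC}\label{cor:B}
Let $\Gamma$ be a virtually polycyclic group without non-trivial finite
normal subgroups, and let $G$ be as in Theorem~\ref{thm:A}. Then $\Gamma$
has a crystallographic embedding into $\Aff(G)$, and any two such
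embeddings are conjugate in $\Aff(G)$.
\end{corABC}

The existence of a crystallographic embedding for a suitable $G$ is
known; see Wilking~\cite{Wi00}. The new assertion is uniqueness. It is
due to Bieberbach for virtually abelian groups, to Lee and
Raymond~\cite{LeRa85} for virtually nilpotent groups, and to
Lee~\cite{Le95} for groups of real type. Baues~\cite{Ba04} proved
uniqueness for a different action, on a nilpotent Lie group, whose linear
part is in general infinite.

The other main feature of the Mal'tsev completion, its functoriality,
can be retained as well. A \emph{virtual homomorphism} is a homomorphism
defined on a subgroup of finite index. Two of them are identified if they
agree on a subgroup of finite index.

\begin{thmABC}\label{thm:C}
There is a functor $\Gamma\mapsto G(\Gamma)$ from virtually polycyclic
groups and virtual homomorphisms to simply connected, solvable Lie
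groups, together with a natural virtual homomorphism from $\Gamma$ to
$G(\Gamma)$ that embeds a finite index subgroup as a Zariski-dense
lattice. The functor preserves short exact sequences. On torsion-free
nilpotent groups it is the Mal'tsev completion.
\end{thmABC}

\subsection*{The shape of the deformation space}

Now let $\Gamma$ be any lattice in any simply connected, solvable Lie
group $G$. Let $N$ be the nilradical of $G$, with Lie algebra $\fn$. For
$\phi\in\cX(\Gamma,G)$ let $\bar\phi\colon\Gamma\to G/N$ be the induced
homomorphism, and put
$$
\cZ(\Gamma,G)=\{\bar\phi\mid\phi\in\cX(\Gamma,G)\}\subseteq\Hom(\Gamma,G/N).
$$
Let $\cD_\phi$ be the image in $\cD(\Gamma,G)$ of the set of all
$\psi\in\cX(\Gamma,G)$ with $\bar\psi=\bar\phi$.

By an \emph{elliptic orbit} we mean a homogeneous space $M/\Cen_M(K)$,
where $M$ is a real linear algebraic group and $K\le M$ is a compact
torus.

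\begin{thmABC}\label{thm:D}
The set $\cZ(\Gamma,G)$ is discrete, and $\Aut(G)$ acts on it through a
finite group. The space $\cD(\Gamma,G)$ is the disjoint union of the open
subsets $\cD_\phi$, one for each orbit. Each $\cD_\phi$ is an elliptic
orbit of real dimension
$$
\dim H^1(\phi(\Gamma),\fn)-\dim H^1(G,\fn).
$$
In particular, $\cD(\Gamma,G)$ is Hausdorff. Each of its components is a
homogeneous complex manifold, homotopy equivalent to a flag manifold of a
compact group.
\end{thmABC}

Here $H^1(G,\fn)$ is continuous cohomology. The closest earlier result is
a theorem of Wang~\cite{Wa63}, which identifies the component of the
inclusion in $\cX(\Gamma,G)$ with the identity component of
$\Aut(\Gamma N)$. The first step in the proof of
Proposition~\ref{pro:piece} is an algebraic form of his theorem.

One calls $\Gamma$ \emph{locally rigid} if the $\Aut(G)$-orbit of the
inclusion is open, and \emph{deformation rigid} if $\Aut(G)_\circ$ is
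transitive on the component of the inclusion. Zariski-dense lattices have
both properties; see \cite[\S7]{St94} and~\cite{BK}. For other lattices
the relation between the two notions is left open in~\cite{BK}.

\begin{corABC}\label{cor:E}
For every lattice $\Gamma$ in $G$ the following are equivalent:
$\Gamma$ is locally rigid; $\Gamma$ is deformation rigid; the restriction
map $H^1(G,\fn)\to H^1(\Gamma,\fn)$ is surjective.
\end{corABC}

\subsection*{The number and variety of components}

Put $W=(\Gamma/[\Gamma,\Gamma])\otimes\R$ and regard $\bar\phi$ as a
linear map $W\to G/N$. The automorphisms of the algebraic hull of
$\Gamma$ that are trivial modulo the Zariski-closure of the Fitting
subgroup induce a $\Q$-defined algebraic group $\mathbf H$ of linear
transformations of $W$. It depends only on $\Gamma$.

\begin{thmABC}\label{thm:F}
The space $\cD(\Gamma,G)$ has finitely many components if and only if,
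for every $\phi\in\cX(\Gamma,G)$,
\begin{enumerate}
\item the orbit $\bar\phi\circ\mathbf H$ is Zariski-closed, and
\item the orbit $\bar\phi\circ\mathbf H_\Z$ is finite.
\end{enumerate}
If $G$ is unipotently connected, these conditions hold for every lattice
in $G$.
\end{thmABC}

Together, Corollary~\ref{cor:E} and Theorem~\ref{thm:F} characterise the
pairs $(\Gamma,G)$ with finite deformation space. They also separate the
roles of the two hypotheses in~\cite{BK}. Zariski-denseness makes every
$\cD_\phi$ a point, while unipotent connectedness makes their number
finite.

No further restriction applies to the elliptic orbits of semisimple
groups that appear in Theorem~\ref{thm:D}.

\begin{thmABC}\label{thm:G}
Let $\fm$ be a real semisimple Lie algebra, let $M=\Aut(\fm)$, and let
$K\le M$ be a compact torus. Then $M/\Cen_M(K)$ is an open and closed
subset of $\cD(\Gamma,G)$ for some lattice $\Gamma$ in some unipotently
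connected group $G$.
\end{thmABC}

Thus every complex flag manifold, every Hermitian symmetric space of
compact or non-compact type, and every period domain is a component of a
deformation space. In particular, components can be compact of positive
dimension.

We point out two limitations. The proofs of Theorems~\ref{thm:A}
and~\ref{thm:C} may select different Lie groups, and we do not know
whether one choice can serve both. Also, all results here concern
homomorphisms. We prove nothing about the quasi-isometric form of
Mal'tsev's theorem, which is a much harder problem.

\medskip\noindent\textit{Organisation.}
Section~\ref{sec:ex} contains examples. Section~\ref{sec:hull} lists the
known facts about algebraic hulls that we use. Theorem~\ref{thm:A},
Corollary~\ref{cor:B} and Theorem~\ref{thm:C} are proved in
Section~\ref{sec:models}, and Theorem~\ref{thm:D} and
Corollary~\ref{cor:E} in Section~\ref{sec:shape}. The last two sections
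prove Theorems~\ref{thm:F} and~\ref{thm:G}.

\medskip\noindent\textit{Notation and terminology.}
A real algebraic group is the group of real points of an $\R$-defined
linear algebraic group, and morphisms are defined over $\R$. Lie algebras
are denoted by the corresponding Gothic letters. We write $\rank\Gamma$
for the Hirsch length and $\Fitt(\Gamma)$ for the Fitting subgroup. A
superscript denotes fixed points, as in $N^S$. Numbered references
to~\cite{BK} follow its first arXiv version.

\section{Instructive examples}\label{sec:ex}

The examples use the notation of Section~\ref{sec:hull} and the formula
$\cD_\id=\bar L/\Cen_{\bar L}(T)$ of Proposition~\ref{pro:piece}.

\begin{exm}
Let $G=\C^g\rtimes\R$, where $t$ acts by $e^{2\pi it}$, and let
$\Gamma=\Z[i]^g\times\Z$. Then $U=\C^g\times\R$, $N=\C^g$, $S=1$, and $T$
is the circle of unit scalars. Hence
$$
\cD_\id=\big(\R^{2g}\rtimes\GL_{2g}(\R)\big)/\GL_g(\C),
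$$
the tautological vector bundle over the space of complex structures on
$\R^{2g}$. The set $\cZ(\Gamma,G)$ consists of all non-zero homomorphisms
$\Gamma\to\Z$, and $\Aut(G)$ acts on it by $\pm1$. So $\cD(\Gamma,G)$ is
a countably infinite union of copies of $\cD_\id$. For $g=1$ this
determines the space that is shown to be uncountable in
\cite[Example~2.1]{BK}.
\end{exm}

\begin{exm}
Let $N$ be the Heisenberg group with $N/[N,N]=\C^g$. Let $G=N\rtimes\R$,
with the same rotations as before, and let $\Gamma$ be the product of a
lattice in $N$ with $\Z$. Now $\bar L=\R\rtimes\mathrm{GSp}_{2g}(\R)$,
and the centraliser of $T$ is $\R\rtimes(\R_{>0}\cdot\mathrm U(g))$. Thus
$\cD_\id$ consists of two copies of the Siegel upper half space.
\end{exm}

\begin{exm}\label{exm:flat}
Let $\Gamma=\Z^2\rtimes\Z$, where the generator acts by $-1$. This is a
lattice in $\C\rtimes\R$. Let $G$ be any simply connected, solvable Lie
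group that contains $\Gamma$ as a lattice. Then $U=\R^3$, and $S$ is
generated by $\mathrm{diag}(-1,-1,1)$. The torus $T$ contains $S$ and is
compact by Lemma~\ref{lem:compact}. So it is a circle of rotations of the
plane $\R^2$, and $N=\R^2$. It follows that
$\cD_\id=\GL_2(\R)/\C^*$. Hence $\Gamma$ is not even locally rigid in
any ambient group.
\end{exm}

\section{Algebraic hulls and lattice embeddings}\label{sec:hull}

We use Mostow's algebraic hull~\cite{Mo70}; see also
\cite[Chap.~IV]{Ra72}. Let $\Gamma$ be a lattice in a simply connected,
solvable Lie group $G$ with nilradical $N$. The following facts are
known.

\smallskip\noindent
\textbf{(H1)} \cite[Proposition~3.3, Lemmas~3.18--3.20]{BK}.
The group $G$ is closed and Zariski-dense in its real algebraic hull
$A=U\rtimes T$. Here $U$ is unipotent with $\dim U=\dim G$, and $T$ is
any maximal torus; it acts faithfully on $U$. These properties
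characterise $A$, and automorphisms of $G$ extend uniquely to $A$. One
has $[A,A]\le N\le U$, so that
$$
A/N=V\times T,\qquad V=U/N.
$$
The subgroup $G/N$ is the graph of a homomorphism $\sigma\colon V\to T$
with discrete kernel $\Pi$. We use this to identify $G/N$ with $V$. The
group $G$ is unipotently connected if and only if $\Pi=0$.

\smallskip\noindent
\textbf{(H2)} \cite[Lemmas~3.1 and 3.4, Propositions~3.7 and 3.9]{BK}.
The Zariski-closure $A_\Gamma$ of $\Gamma$ in $A$ is the real algebraic
hull of $\Gamma$. It contains $U$, so $A_\Gamma=U\rtimes S$ with
$S\le T$. It carries a $\Q$-structure in which $\Gamma$ consists of
rational points. The lattice is Zariski-dense in $G$ if and only if
$A_\Gamma=A$. Every homomorphism $\Gamma\to\R$ extends to $A_\Gamma$.
Every $\phi\in\cX(\Gamma,G)$ extends uniquely to an embedding
$\Phi\colon A_\Gamma\to A$ with $\Phi(U)=U$. A discrete subgroup of $G$
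has rank at most $\dim G$, with equality if and only if it is a lattice.

\smallskip\noindent
\textbf{(H3)} \cite[\S4, Corollary~5.4]{BK}.
The group $\Gamma\cap N$ is a lattice in $N$, and the image of $\Gamma$
is a lattice in $V$. The group $\Fitt(\Gamma)=\Gamma\cap U$ is a lattice
in $G\cap U$, so its image in $V$ has finite index in $\Pi$. Its
Zariski-closure $F$ contains $N$, and $F/N=\R\Pi$ is the kernel of the
split component of $d\sigma$. In particular, $F=N$ if $G$ is unipotently
connected.

\smallskip\noindent
\textbf{(H4)} \cite{Au73}, \cite[Propositions~3.10 and 5.3]{BK}.
Every polycyclic group has a finite index subgroup which is a
Zariski-dense lattice in a unipotently connected group. An automorphism
of $G$ that fixes a Zariski-dense lattice pointwise is trivial.

\smallskip\noindent
\textbf{(H5)} \cite[Lemma~4.36]{Ra72}.
The Zariski-closure of the image of $\Gamma$, or of $G$, under a linear
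representation has a unipotent radical of dimension at most $\dim G$.

\smallskip
We also use that any two Levi subgroups of a real algebraic group are
conjugate under its unipotent radical. Write
$\ft=\ft_{\mathrm s}\oplus\ft_{\mathrm c}$ for the decomposition into
split and compact parts.

\begin{lem}\label{lem:compact}
The group $S$ contains the maximal split subtorus of $T$.
\end{lem}

\begin{proof}
The image of $G$ in the algebraic torus $T/S$ is Zariski-dense. It is
also compact, being a continuous image of $G/\Gamma$. So this torus is
anisotropic, and every split subtorus of $T$ maps trivially to it.
\end{proof}

\section{Rigid and functorial models}\label{sec:models}

\subsection{A family of ambient groups}\label{sec:family}
Let $\Gamma$ be virtually polycyclic. By (H4), after passing to a finite
index subgroup, we may assume that $\Gamma$ is a Zariski-dense lattice in
a unipotently connected group $G_0$. We apply the notation of
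Section~\ref{sec:hull} to $G_0$ and write $\sigma=\exp\circ\lambda_0$
with $\lambda_0\colon V\to\ft$ linear. By (H3), the split component
$\lambda_{\mathrm s}\colon V\to\ft_{\mathrm s}$ of $\lambda_0$ is
injective.

For a linear map $\lambda\colon V\to\ft$ let $G_\lambda\le A$ be the
preimage of the graph of $\exp\circ\lambda$. This is a closed, simply
connected subgroup of dimension $\dim U$. Let $\Gamma_V$ be the image of
$\Gamma$ in $V$, and let $\Lambda\le\ft_{\mathrm c}$ be the kernel of
$\exp\colon\ft\to T$. Then
$$
E=\{\eta\in\Hom(V,\ft)\mid\eta(\Gamma_V)\subseteq\Q\Lambda\}
$$
is a finite-dimensional vector space over $\Q$.

\begin{lem}\label{lem:family}
Let $\lambda\in\lambda_0+E$. Then $\Gamma\cap G_\lambda$ has finite index
in $\Gamma$ and is a Zariski-dense lattice in $G_\lambda$. The group
$G_\lambda$ is unipotently connected, with nilradical $N$ and hull $A$.
\end{lem}

\begin{proof}
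The maps $\exp\circ\lambda$ and $\exp\circ\lambda_0$ agree on $m\Gamma_V$
for some $m\ge1$. So $\Gamma\cap G_\lambda$ has finite index in $\Gamma$.
It is discrete of rank $\dim G_\lambda$, hence a lattice. It is
Zariski-dense in the Zariski-connected group $A$, so $A$ is the hull of
$G_\lambda$. The split component of $\lambda$ is $\lambda_{\mathrm s}$.
Thus $\exp\circ\lambda$ is injective and $G_\lambda\cap U=N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
An automorphism $\Phi$ of $A$ with $\Phi(N)=N$ preserves both factors of
$A/N=V\times T$. So it induces linear maps $\Phi_V$ on $V$ and
$\Phi_\ft$ on $\ft$, and
\begin{equation}\label{eq:transport}
\Phi^{-1}(G_\lambda)=G_{\lambda'},\qquad
\lambda'=\Phi_\ft^{-1}\circ\lambda\circ\Phi_V .
\end{equation}
Let $\mathcal W$ be the group of those pairs $(\Phi_V,\Phi_\ft)$ that
satisfy
$\lambda_{\mathrm s}\circ\Phi_V=\Phi_\ft\circ\lambda_{\mathrm s}$.
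This group is finite. Indeed, $\Phi_\ft$ permutes the weights of $T$ on
$\fu_\C$, and these span $\ft_\C^*$. Moreover, $\Phi_\ft$ determines
$\Phi_V$, because $\lambda_{\mathrm s}$ is injective.

The group $\mathcal W$ acts on $\Hom(V,\ft)$ by
$\lambda\mapsto\lambda'$. It need not preserve $\lambda_0+E$, since
$\Phi_V$ need not be rational with respect to $\Gamma_V$. Averaging over
$\mathcal W$ is therefore not available, and we use a nearest point
instead.

Regard $\Hom(V,\ft)$ as a vector space over $\Q$. Let $Y$ be the
$\Q$-span of all $\mathcal W$-translates of $\lambda_0$ and of $E$. This
space is finite-dimensional and $\mathcal W$-invariant. Choose a
$\mathcal W$-invariant, positive definite, symmetric $\Q$-bilinear form
$Y\times Y\to\Q$. Let $\lambda$ be the unique element of $\lambda_0+E$
that is orthogonal to $E$. It is strictly shorter than every other
element of $\lambda_0+E$. Put $G=G_\lambda$ and $\Delta=\Gamma\cap G$.
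Lemma~\ref{lem:family} gives every assertion of the theorem except
rigidity.

Let $\Delta'\le\Delta$ have finite index, and let
$\phi\in\cX(\Delta',G)$. The group $A$ is the hull of both $\Delta'$ and
$G$. By (H2), $\phi$ extends to an embedding $\Phi\colon A\to A$, which
is an automorphism because $A$ is Zariski-connected. By (H3), the Fitting
subgroups of $\Delta'$ and of $\phi(\Delta')$ both have Zariski-closure
$N$. Hence $\Phi(N)=N$.

Define $\lambda'$ by~\eqref{eq:transport}. Then $\Delta'$ lies in both
$G_\lambda$ and $G_{\lambda'}$. So $\lambda'-\lambda$ maps the image of
$\Delta'$ in $V$ into $\Lambda$, and therefore $\lambda'-\lambda\in E$.
Taking split components shows that $(\Phi_V,\Phi_\ft)\in\mathcal W$.
Thus $\lambda'$ lies in $\lambda_0+E$ and has the same length as
$\lambda$, which forces $\lambda'=\lambda$. Consequently $\Phi(G)=G$, and
$\Phi|_G$ is an automorphism of $G$ extending $\phi$. \qed

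\subsection{Proof of Corollary~\ref{cor:B}}
The derived series of $G$ consists of characteristic closed subgroups,
and its factors are real vector spaces. A finite group has no cohomology
in positive degree with coefficients in such a space. By induction along
the series, every extension of $G$ by a finite group splits, and every
$1$-cocycle of a finite group with values in $G$ is a coboundary.

We may shrink $\Delta$ so that it is normal in $\Gamma$. By rigidity and
(H4), conjugation by $\gamma\in\Gamma$ extends uniquely from $\Delta$ to
$G$. This defines an action of $\Gamma$ on $G$ in which $\Delta$ acts by
conjugation. The group
$$
\widehat G=(G\rtimes\Gamma)/\{(\delta^{-1},\delta)\mid\delta\in\Delta\}
$$
contains $\Gamma$ and is an extension of $G$ by $\Gamma/\Delta$. So
$\widehat G=G\rtimes Q$ with $Q$ finite. The resulting homomorphism
$\widehat G\to\Aff(G)$ is the identity on $G$ and has finite kernel. It
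is therefore injective on $\Gamma$, and its restriction to $\Gamma$ is
crystallographic.

Let $\rho_1,\rho_2$ be crystallographic embeddings. Choose a finite index
normal subgroup $\Delta'$ of $\Gamma$, contained in $\Delta$, which both
of them map into $G$. Since $\Delta'$ is rigid, we can conjugate by
elements of $\Aut(G)$ so that both restrict to the inclusion on
$\Delta'$. Then $c(\gamma)=\rho_2(\gamma)\rho_1(\gamma)^{-1}$ centralises
$\Delta'$. By (H4), the centraliser of $\Delta'$ in $\Aff(G)$ is the
group $C=\{(g,\Inn(g)^{-1})\mid g\in G\}$ of right translations. This is
a normal subgroup isomorphic to $G$. Hence $c$ is a $1$-cocycle of the
finite group $\Gamma/\Delta'$ with values in $C$. It is a coboundary, so
$\rho_1$ and $\rho_2$ are conjugate under $C$. \qed

\subsection{Proof of Theorem~\ref{thm:C}}
We fix a logarithm once and for all. The same device is familiar from the
theory of regular singular connections; compare~\cite{De70}. Choose a
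$\Q$-linear projection $a\colon\R\to\R$ with kernel $2\pi\Q$, and put
$$
\ell(re^{i\theta})=\log r+i\,a(\theta).
$$
Then $\ell\colon\C^*\to\C$ is a homomorphism that commutes with complex
conjugation, and $z^{-1}e^{\ell(z)}$ is always a root of unity.

Let $g=g_{\mathrm s}g_{\mathrm u}$ be the Jordan decomposition of an
element of a real algebraic group. The rule
$\chi\mapsto\ell(\chi(g_{\mathrm s}))$ is a homomorphism from the
character group of the Zariski-closure of $\langle g_{\mathrm s}\rangle$
to $\C$. So it defines an element $X$ of the real Lie algebra of that
closure. Put $\Log g=X+\log g_{\mathrm u}$. The map $\Log$ commutes with
morphisms of algebraic groups and is additive on commutative groups.
Moreover, $g^{-1}\exp(\Log g)$ has finite order.

Let $\Delta$ be a polycyclic group which is Zariski-dense in a
Zariski-connected real algebraic group $B$. Let $\fg(\Delta)$ be the real
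span of $\Log\Delta$. It does not change on passing to a finite index
subgroup, since $\Log g^m=m\Log g$. The derived group $B'$ is unipotent
and is the Zariski-closure of $[\Delta,\Delta]$. So its Lie algebra is
spanned by $\log[\Delta,\Delta]$ and has dimension at most
$\rank[\Delta,\Delta]$. Modulo this Lie algebra, $\Log$ is a homomorphism
on $\Delta/[\Delta,\Delta]$. Therefore
\begin{equation}\label{eq:dim}
\fg(\Delta)\text{ is a Lie subalgebra, and }\dim\fg(\Delta)\le\rank\Delta .
\end{equation}
Modulo $B'$, the map $\delta\mapsto\delta^{-1}\exp(\Log\delta)$ is a
homomorphism with finite image. Hence the connected subgroup with Lie
algebra $\fg(\Delta)$ contains a finite index subgroup of $\Delta$.

Now take $\Gamma\le A$ as in Section~\ref{sec:family}. Applying $\Log$ to
the $T$-components of elements of $\Gamma$ gives a homomorphism
$\Gamma_V\to\ft$. Its linear extension $\lambda$ lies in $\lambda_0+E$.
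The space $\fg(\Gamma)$ contains $\fn$ and maps onto the graph of
$\lambda$. So it is the Lie algebra of $G_\lambda$, and has dimension
$\rank\Gamma$. We set $G(\Gamma)=G_\lambda$, and Lemma~\ref{lem:family}
provides the lattice. If $\Gamma$ is nilpotent, then $T=1$ and
$G(\Gamma)=U$ is the Mal'tsev completion.

Let $f$ be a virtual homomorphism from $\Gamma_1$ to $\Gamma_2$. Restrict
it to a finite index subgroup whose graph $\Delta\le A_1\times A_2$ has
Zariski-connected closure. The first projection maps $\fg(\Delta)$ onto
$\fg(\Gamma_1)$, and it is an isomorphism by~\eqref{eq:dim}. So
$\fg(\Delta)$ is the graph of a homomorphism
$\fg(\Gamma_1)\to\fg(\Gamma_2)$ that sends $\Log\gamma$ to
$\Log f(\gamma)$. This property determines the homomorphism, which gives
functoriality. It integrates to a homomorphism $G(f)$. The graph of
$G(f)$ is the connected subgroup with Lie algebra $\fg(\Delta)$, so it
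contains a finite index subgroup of $\Delta$. Thus $G(f)$ virtually
extends $f$.

If $f$ is surjective, so is $G(f)$. If $f$ is injective, the image of
$G(f)$ is a simply connected, solvable group containing a discrete
subgroup of rank $\rank\Gamma_1$. By (H2) it has dimension at least
$\dim G(\Gamma_1)$, so $G(f)$ is injective. Exactness in the middle
follows because rank is additive in short exact sequences. \qed

\section{Description of the space $\cD(\Gamma,G)$}\label{sec:shape}

From now on $\Gamma$ is an arbitrary lattice in an arbitrary simply
connected, solvable Lie group $G$, of dimension $n$.

\subsection{Reduction modulo the nilradical}

\begin{lem}\label{lem:finite}
The set $\cZ(\Gamma,G)$ is contained in at most $n!$ cosets of
$\Hom(\Gamma,\Pi)$ in $\Hom(\Gamma,V)$. In particular, it is discrete.
\end{lem}

\begin{proof}
List the characters of the composition factors of $\fu_\C$. Under $A$
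they are characters $\chi_1,\dots,\chi_n$ of $T$, and under $\Gamma$ they
are characters $\psi_1,\dots,\psi_n$. Let $\phi\in\cX(\Gamma,G)$ have the
extension $\Phi$. The differential of $\Phi|_U$ intertwines the action of
$\gamma$ with the action of $\phi(\gamma)$, whose $T$-component is
$\sigma\bar\phi(\gamma)$. So the characters $\chi_i\circ\sigma\bar\phi$
are a permutation of the $\psi_i$. Since $T$ acts faithfully, this
permutation determines $\sigma\bar\phi$. That in turn determines
$\bar\phi$ modulo $\Hom(\Gamma,\Pi)$.
\end{proof}

The map $\phi\mapsto\bar\phi$ is continuous, so its fibres are open and
closed. Let $\Aut^1(G)$ be the group of automorphisms that act trivially
on $V=G/N$. Since $\bar\phi(\Gamma)$ spans $V$, this group is the
stabiliser of every $\bar\phi$. It contains $\Aut(G)_\circ$, because
$\cZ(\Gamma,G)$ is discrete. It therefore has finite index in the real
algebraic group $\Aut(G)=\Aut(\fg)$.

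Hence $\cD(\Gamma,G)$ is the disjoint union of the open sets $\cD_\phi$,
indexed by the $\Aut(G)$-orbits on $\cZ(\Gamma,G)$. Each $\cD_\phi$ is
the quotient of a single fibre by $\Aut^1(G)$. Replacing $\Gamma$ by
$\phi(\Gamma)$, it suffices to describe $\cD_\id$.

\subsection{The homogeneous pieces}
Let $L$ be the real algebraic group of automorphisms of $U$ that commute
with $S$ and induce the identity on $U/N$. It contains $T$, and it
contains $\Inn(N^S)$ as a normal unipotent subgroup. Put
$\bar L=L/\Inn(N^S)$.

\begin{pro}\label{pro:piece}
The space $\cD_\id$ is homeomorphic to $\bar L/\Cen_{\bar L}(T)$, and
this is an elliptic orbit.
\end{pro}

\begin{proof}
The real algebraic group $P=N\rtimes L$ acts on $A_\Gamma=U\rtimes S$ by
the automorphisms
$$
(x,\alpha)\cdot us=x\,\alpha(u)\,s\,x^{-1}.
$$
They are trivial modulo $N$, so they map $\Gamma$ into $\Gamma N\le G$.
The images are discrete of rank $n$, hence lattices. Thus the $P$-orbit
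of the inclusion lies in the fibre of the inclusion.

Conversely, let $\phi$ lie in this fibre. By Zariski-denseness, its
extension $\Phi$ is congruent to the inclusion modulo $N$. So $\Phi(S)$
is a Levi subgroup of $N\rtimes S$. After composing with conjugation by
an element of $N$, we may assume that $\Phi$ fixes $S$ pointwise. Then
$\Phi|_U\in L$. Hence the fibre equals the orbit.

The stabiliser of the inclusion is the kernel of the action, namely
$$
P_0=\{(x,\Inn(x)^{-1})\mid x\in N^S\}.
$$
Evaluation on $k$ generators of $\Gamma$ identifies the fibre with an
orbit of $P$ in $A_\Gamma^k$. Orbits of real algebraic actions are
locally closed, so the fibre is homeomorphic to $P/P_0$.

The same argument, with $T$ in place of $S$, shows that $\Aut^1(G)$
consists of the automorphisms induced by $N\rtimes\Cen_L(T)$. Therefore
$$
\cD_\id=(N\rtimes\Cen_L(T))\backslash P/P_0
=\Cen_L(T)\backslash L/\Inn(N^S).
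$$
Suppose that $\alpha\in L$ centralises $T$ modulo $\Inn(N^S)$. Then
$\alpha T\alpha^{-1}$ is a Levi subgroup of $\Inn(N^S)\rtimes T$, so
$\alpha\in\Inn(N^S)\Cen_L(T)$. Thus $\Cen_L(T)$ maps onto
$\Cen_{\bar L}(T)$, and inversion gives the stated homeomorphism.

Finally, $S$ is central in $L$. By Lemma~\ref{lem:compact}, the
centraliser of $T$ in $\bar L$ is therefore the centraliser of its
maximal compact subtorus.
\end{proof}

\begin{lem}\label{lem:coh}
The restriction map $H^1(G,\fn)\to H^1(\Gamma,\fn)$ is identified with
the inclusion of the Lie algebra of $\Cen_{\bar L}(T)$ in the Lie algebra
of $\bar L$.
\end{lem}

\begin{proof}
The Lie algebra of $L$ consists of the $S$-invariant derivations
$\fu\to\fn$. The Lie algebra of $\Inn(N^S)$ consists of the inner ones
among them that come from $\fn$. Since $S$ and $T$ act semisimply, the
two Lie algebras in the statement are $H^1(\fu,\fn)^T$ and
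$H^1(\fu,\fn)^S$. By~\cite{Ho61}, these are the first cohomology groups
of $A$ and of $A_\Gamma$ with coefficients in $\fn$, computed with
regular cocycles.

A cocycle on $\Gamma$ defines a homomorphism
$\Gamma\to\fn\rtimes A_\Gamma$. The Zariski-closure of its image maps
onto $A_\Gamma$ with unipotent kernel. This kernel is trivial by (H5),
because $\dim U=n$. So the cocycle extends uniquely to a regular cocycle
on $A_\Gamma$. The same argument extends continuous cocycles from $G$ to
$A$. The lemma follows.
\end{proof}

For completeness we recall the standard properties of elliptic orbits.

\begin{lem}\label{lem:elliptic}
An elliptic orbit $M/\Cen_M(K)$ has an $M$-invariant complex structure.
It has finitely many components, each homotopy equivalent to a flag
manifold of a compact group.
\end{lem}

\begin{proof}
Choose $\xi\in\mathfrak k$ such that $\ker\ad\xi$ is the Lie algebra
$\mathfrak c$ of $\Cen_M(K)$. Let $\mathfrak q\subseteq\fm_\C$ be the sum
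of the eigenspaces of $\ad\xi$ with eigenvalues in $i\R_{\ge0}$. This is
a subalgebra normalised by $\Cen_M(K)$, with
$\mathfrak q+\bar{\mathfrak q}=\fm_\C$ and
$\mathfrak q\cap\bar{\mathfrak q}=\mathfrak c_\C$. So it defines an
invariant complex structure.

Write $M=R\rtimes M'$ with $R$ unipotent. We may choose the Levi subgroup
$M'$ to have a Cartan decomposition $M'=K'\exp\mathfrak p$ with
$K\le K'$. Then $\Cen_M(K)=R^K\Cen_{K'}(K)\exp\mathfrak p^K$. Hence the
inclusion of $K'/\Cen_{K'}(K)$ in $M/\Cen_M(K)$ is a homotopy
equivalence, and the former is a finite union of flag manifolds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D} and Corollary~\ref{cor:E}]
The theorem follows from Lemma~\ref{lem:finite} and the discussion after
it, Proposition~\ref{pro:piece}, and Lemmas~\ref{lem:coh}
and~\ref{lem:elliptic}.

The lattice $\Gamma$ is locally rigid if and only if its class is an open
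point of the manifold $\cD_\id$, that is, if and only if
$\dim\cD_\id=0$. By Lemma~\ref{lem:coh}, this means that the restriction
map is surjective. It also means that the image of $\Aut^1(G)$ is open in
the Lie group $P/P_0$. That holds precisely when $\Aut(G)_\circ$ maps
onto the identity component of $P/P_0$, which is the component of the
inclusion in $\cX(\Gamma,G)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:F}}

By Theorem~\ref{thm:D} and Lemma~\ref{lem:elliptic}, the space
$\cD(\Gamma,G)$ has finitely many components if and only if
$\cZ(\Gamma,G)$ is finite. By Lemma~\ref{lem:finite}, this holds if and
only if all the sets
$$
\Omega_\phi=\cZ(\Gamma,G)\cap\big(\bar\phi+\Hom(\Gamma,\Pi)\big)
$$
are finite. If $G$ is unipotently connected, then $\Pi=0$ and each
$\Omega_\phi$ is a point. So the last assertion of the theorem follows
from the first.

\subsection{Lattice points on an orbit}
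Fix $\phi$ and identify $\Gamma$ with $\phi(\Gamma)$. Choose $T$ so that
$S$ is defined over $\Q$. By (H2), $W$ is the maximal vector group
quotient of $A_\Gamma$. Every automorphism of $A_\Gamma$ that is trivial
modulo $U$ is the product of conjugation by an element of $U$ and an
automorphism that fixes $S$ pointwise. Hence $\mathbf H$ is the image in
$\GL(W)$ of the $\Q$-defined group of automorphisms of $U$ that commute
with $S$ and are trivial modulo $F$. Let $H$ be the image of the group of
real points. It is an open subgroup of finite index in $\mathbf H_\R$.

We claim that
\begin{equation}\label{eq:orbit}
\Omega_\phi=(\bar\phi\circ H)\cap\big(\bar\phi+\Hom(\Gamma,\Pi)\big).
\end{equation}
Suppose that $\bar\psi\in\Omega_\phi$. Then $\psi(\gamma)$ and $\gamma$
have the same $T$-component, and their $V$-components differ by an
element of $\Pi\le F/N$. So the extension of $\psi$ is an automorphism of
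$A_\Gamma$ that is trivial modulo $F$. It induces an element $h\in H$
with $\bar\psi=\bar\phi\circ h$.

Conversely, let an automorphism of $A_\Gamma$, trivial modulo $F$, induce
an element $h$ with $\bar\phi\circ h-\bar\phi\in\Hom(\Gamma,\Pi)$. It
leaves the $T$-component of $\gamma\in\Gamma$ unchanged and alters the
$V$-component by an element of $\Pi=\ker\sigma$. So it maps $\Gamma$ into
$G$, and the image is a lattice by (H2). This proves~\eqref{eq:orbit}.

Give $V$ the $\Q$-structure defined by the lattice $\bar\phi(\Gamma)$.
Then $\bar\phi$ is a rational point of $\Hom(W,V)$. By (H3),
$\Hom(\Gamma,\Pi)$ is a lattice consisting of rational points in the
subspace $\Hom(W,F/N)$. This subspace contains
$\bar\phi\circ h-\bar\phi$ for every $h\in\mathbf H_\R$.

\subsection{The conditions are necessary}
A sufficiently small congruence subgroup of $\mathbf H_\Z$ moves
$\bar\phi$ only by elements of $\Hom(\Gamma,\Pi)$. Its intersection with
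$H$ has finite index in $\mathbf H_\Z$. So $\Omega_\phi$ is infinite if
condition (2) fails for $\phi$.

Assume that (2) holds. The integral points of the unipotent radical of
$\mathbf H$ are Zariski-dense in that radical, so the radical fixes
$\bar\phi$. Hence
\begin{equation}\label{eq:levi}
\bar\phi\circ\mathbf H=\bar\phi\circ\mathbf M
\end{equation}
for a $\Q$-defined Levi subgroup $\mathbf M$ of $\mathbf H$.

Suppose that this orbit is not closed. By the rational Hilbert--Mumford
theorem \cite[Corollary~4.3]{Ke78}, there is a $\Q$-defined cocharacter
$\mu$ of $\mathbf M$ such that $\bar\phi\circ\mu(t)$ has a limit outside
the orbit as $t\to0$. Thus $\bar\phi\circ\mu(t)$ is a non-constant
polynomial in $t$ with rational coefficients. For a suitable $m$ and all
positive integers $t\equiv1\pmod m$, its value is congruent to $\bar\phi$
modulo $\Hom(\Gamma,\Pi)$. Also $\mu(t)\in H$ for $t>0$.
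By~\eqref{eq:orbit}, the set $\Omega_\phi$ is infinite.

\subsection{The conditions are sufficient}
Assume that (1) and (2) hold for all embeddings. By~\eqref{eq:orbit}
and~\eqref{eq:levi}, the set $\Omega_\phi$ lies in the intersection of a
lattice of rational points with a closed orbit of the reductive group
$\mathbf M$. By the finiteness theorem of Borel and Harish-Chandra
\cite[Theorem~6.9]{BHC62}, such an intersection is contained in finitely
many orbits of $\mathbf M_\Z$. Each orbit that meets $\Omega_\phi$ passes
through some $\bar\psi$ with $\psi\in\cX(\Gamma,G)$. It is therefore
finite, by condition (2) for $\psi$. Hence $\Omega_\phi$ is finite. \qed

\section{Proof of Theorem~\ref{thm:G}}

We first encode $\fm$ in a graded nilpotent Lie algebra. The idea of
prescribing automorphism groups in this way goes back to Bryant and
Groves~\cite{BrGr86}. We then use a hyperbolic automorphism to remove all
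automorphisms that do not respect the grading.

\subsection{The nilradical}
The Lie algebra $\fm$ has a rational form $\fm_\Q$; see~\cite{Bo63}.
Using the Killing form to raise indices, regard the Killing form as a
tensor $\kappa\in\fm_\Q^{\otimes2}$ and the bracket as a tensor
$c\in\fm_\Q^{\otimes3}$. Suppose that $g\in\GL(\fm)$ preserves the line
through $c\otimes\kappa$. Then it preserves the lines through $c$ and
through $\kappa$, so it multiplies the bracket by a scalar. It is
therefore a scalar multiple of an automorphism. Thus the stabiliser of
this line is $\R^*\times M$.

Let $\mathfrak f$ be the free nilpotent Lie algebra of class $5$ on the
vector space $\fm_\Q$. It acts by left multiplication on the truncated
tensor algebra
$$
B=\Big(\bigoplus_{j=0}^5\fm_\Q^{\otimes j}\Big)\Big/\Q\,(c\otimes\kappa).
$$
Let $\fn_0=B\rtimes\mathfrak f$, with $B$ abelian. Give weight $j$ to the
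degree $j$ part of $\mathfrak f$, and weight $6+j$ to the degree $j$ part
of $B$. Then $\fn_0$ is positively graded, and it is generated by its
parts of weights $1$ and $6$. A pair of invertible linear maps on these
two parts extends to an automorphism if and only if the first map
preserves the line through $c\otimes\kappa$. So the group of graded
automorphisms of $\fn_0\otimes\R$ is
$$
M_0=\R^*\times M\times\R^*.
$$
For $r\in\R^*$ let $\delta(r)\in M_0$ be multiplication by $r^j$ on the
part of weight~$j$.

\subsection{The lattice and the ambient group}
Let $\epsilon=(3+\sqrt5)/2$, a unit with Galois conjugate
$\epsilon^{-1}$. Regard $\fn_0\otimes\Q(\epsilon)$ as a rational Lie
algebra. Its real form is
$$
\fn=(\fn_0\otimes\R)\oplus(\fn_0\otimes\R).
$$
Let $N$ be the corresponding simply connected group. Choose a graded Lie
ring $\fn_\Z$ that is a $\Z$-form of $\fn_0$. For a suitable integer $m$,
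the set $m\,\fn_\Z\otimes\Z[\epsilon]$ is closed under the
Baker--Campbell--Hausdorff product. Its exponential is a lattice
$\Gamma_N$ in $N$, invariant under
$(\delta(\epsilon),\delta(\epsilon^{-1}))$.

Choose a homomorphism $h\colon\R/\Z\to K$ that separates the weights of
$K$ on $\fm_\C$. Its image then has the same centraliser in $M$ as $K$.
Let $G=N\rtimes\R$, where $t\in\R$ acts by
$$
\sigma(t)=\big(\delta(\epsilon^t)\,h(t),\ \delta(\epsilon^{-t})\big).
$$
Since $h(1)$ is trivial, $\Gamma=\Gamma_N\rtimes\Z$ is a lattice in $G$.

The hull of $G$ is $U\rtimes T$, where $U=N\times\R$ and $T$ is the
Zariski-closure of $\sigma(\R)$. The map $\sigma$ is injective, so $G$ is
unipotently connected with nilradical $N$. We have
$$
S=\{(\delta(r),\delta(r^{-1}))\mid r\in\R^*\},
$$
and the maximal compact subtorus of $T$ is the image of $h$, acting on
the first summand of $\fn$.

The weights of $S$ are positive on the first summand of $\fn$, negative
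on the second, and zero on the factor $\R$ of $U$. Hence $N^S=1$ and
$\bar L=L=M_0\times M_0$. Proposition~\ref{pro:piece} now gives
$$
\cD_\id=(M_0\times M_0)/\big(\Cen_{M_0}(K)\times M_0\big)=M/\Cen_M(K).
$$
By Theorem~\ref{thm:D}, this is an open and closed subset of
$\cD(\Gamma,G)$. \qed

\end{document}
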